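\documentclass[12pt,a4paper]{amsart}
\usepackage[top=35mm, bottom=35mm, left=30mm, right=30mm]{geometry}
\usepackage{amssymb}
\usepackage{mathptmx}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{ques}{Question}
\newtheorem{exa}[thm]{Example}

\begin{document}
\title{Finiteness of higher rank lattice actions on open manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a form of Zimmer's conjecture for manifolds that need not be compact: (1) if $M$ is a connected $d$-manifold with finite dimensional homology and $\Gamma$ is a lattice in a simple Lie group with finite center and real rank greater than $2d$, then every $C^{1+\alpha}$ action of $\Gamma$ on $M$ factors through a finite group; (2) in particular, this holds for actions on $\mathbb R^d$ of finite index subgroups of $SL_n(\mathbb Z)$ with $n\geq 2d+2$. No invariant measure and no control at infinity are assumed. The main tool is a $d$-dimensional substitute for the orderings that an action on a one-dimensional space induces on finite subsets of the group.
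\end{abstract}

\maketitle

\section{Introduction}

Throughout, $G$ is a connected simple Lie group with finite center and real rank $r\geq 2$. A lattice $\Gamma$ in $G$ is called a {\it higher rank lattice of rank $r$}, and an action is {\it finite} if it factors through a finite group. Zimmer's conjecture predicts that the actions of $\Gamma$ on compact manifolds of small dimension are finite. Brown, Fisher and Hurtado proved this for $C^{1+\alpha}$ actions on closed manifolds in a range that includes all dimensions below $r$ (\cite{BFH1,BFH2,BFH3}). The $C^1$ case was taken up by Brown, Damjanovi\'c and Zhang (\cite{BDZ}), and Lee and Miller recently obtained the conjectured bounds for smooth volume preserving actions on closed manifolds (\cite{LM}). On the line, finiteness is known even for actions by homeomorphisms: this is due to Witte Morris for finite index subgroups of $SL_n(\mathbb Z)$ and to Deroin and Hurtado in general (\cite{Wi,DH}).

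\medskip

Much less is known about open manifolds of dimension at least two. It is conjectured that every action of a torsion-free finite index subgroup of $SL_n(\mathbb Z)$ on $\mathbb R^d$ with $2\leq d<n$ is finite (\cite[Conjecture 3.1]{Ye}). Bridson and Vogtmann proved the corresponding statement for $SL_n(\mathbb Z)$ itself by means of its finite subgroups (\cite{BV}). Bestvina and Feighn excluded properly discontinuous actions (\cite{BF}), and a theorem of Calegari reduces $C^1$ actions on the plane with a bounded orbit to the one-dimensional case (\cite{Ca}). As far as we know, the conjecture was open for every pair $(d,n)$, even for $C^\infty$ actions on the plane. The methods for closed manifolds do not apply as they stand, because orbits and averages of measures may escape to infinity, where the derivatives of the generators satisfy no bound.

\medskip

Some hypothesis on the topology is necessary, since every finitely generated group acts freely on an open surface. We say that $M$ is of {\it finite type} if $H_*(M;\mathbb F)$ is finite dimensional for some field $\mathbb F$, and then write $k(M)$ for the largest $k$ with $H_k(M;\mathbb F)\neq0$. Contractible manifolds and interiors of compact manifolds are of finite type.

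\begin{thm}\label{main1}
Let $\Gamma$ be a higher rank lattice of rank $r$, and let $M$ be a connected smooth $d$-manifold of finite type. If $r>2d-k(M)$, then for each $\alpha>0$ every $C^{1+\alpha}$ action of $\Gamma$ on $M$ is finite.
\end{thm}

Here the H\"older condition on derivatives is only local. For closed $M$ one can take $k(M)=d$, which gives back the known bound $r>d$. At the other extreme we obtain the following.

\begin{thm}\label{main2}
Let $n\geq 2d+2$, and let $\Gamma$ be a finite index subgroup of $SL_n(\mathbb Z)$, or any other lattice in $SL_n(\mathbb R)$. Then every $C^{1+\alpha}$ action of $\Gamma$ on $\mathbb R^d$, or on any contractible $d$-manifold, is finite.
\end{thm}

So in each dimension the differentiable form of the conjecture holds for all large $n$; for the plane, $n\geq6$ suffices. We do not treat actions by homeomorphisms, and the range $d<n\leq 2d+1$ remains open.

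\medskip

The proof has a point in common with the work of Shi and Xu on dendrites (\cite[Sections 3 and 4]{SX}). Near a fixed end point they have no uniform control of the action, so they handle one finite subset of the group at a time. The one-dimensionality of an arc orders this subset, and the resulting finite data are then played against the rigidity of the lattice. We too handle one finite subset at a time, having no control at the ends of $M$. Our finite subsets are arranged in cubes, and the ordering is replaced by an argument in the spirit of the Lebesgue covering theorem and the Hex theorem (\cite{HW,Ga}). It gives a chain across the cube along which some point stays in a fixed compact set while the singular values of the derivative stay almost constant. The second requirement is modeled on the choice of a direction with vanishing Lyapunov exponents in \cite{BRW,BDZ}. Such a chain gives a polynomial lower bound for a matrix coefficient, and exponential decay then forces an absolutely continuous invariant probability measure to exist.

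Invariant measures were obtained from invariant $L^2$ vectors in \cite{KLZ}, and the device of retracting random flats into the thick part is taken from Leuzinger and Young (\cite{LY}). The last step begins with Zimmer's discrete spectrum argument (\cite{Zi}) and ends with Thurston stability (\cite{Th}). Section \ref{examples} contains examples that clarify the hypotheses.

\section{Preliminaries}

This section fixes the notation and states the known results that we use.

\subsection{Group actions}\label{actions}
Manifolds are smooth, second countable, without boundary and of dimension $d\geq1$. An action is $C^{1+\alpha}$, where $0<\alpha\leq1$, if each element acts by a $C^1$ diffeomorphism whose derivative is locally $\alpha$-H\"older. We fix a complete smooth Riemannian metric $(q_x)_{x\in M}$. Norms, exponential maps, volumes and Jacobians refer to it unless we say otherwise.

Let $\widehat M$ be the bundle whose fiber over $x$ is the set of inner products on $T_xM$. Each fiber is a copy of $GL_d(\mathbb R)/O(d)$, a complete simply connected Riemannian manifold of nonpositive curvature whose balls have at most exponential volume growth. We normalize its distance $\delta$ so that $\delta(q_x,B^*q_{x'})$ is the Euclidean norm of the vector of logarithms of the singular values of $B:T_xM\to T_{x'}M$. Give $\widehat M$ the measure obtained by integrating the volumes of the fibers over $M$. A $C^1$ action of $\Gamma$ lifts to $\widehat M$ and maps fibers isometrically to fibers. Hence
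\[ (\pi(\gamma)\xi)(x,q)=\xi(\gamma^{-1}(x,q))\,{\rm Jac}_x(\gamma^{-1})^{1/2} \]
defines a unitary representation $\pi$ on $L^2(\widehat M)$. It preserves the cone of nonnegative functions.

\subsection{Dimension}\label{dimension}
Let $\Phi$ be a continuous map from a compact metric space to an $n$-manifold, and let $Y$ be the space of connected components of the fibers of $\Phi$, with the quotient topology. Then $Y$ is compact and metrizable, and the map induced by $\Phi$ on $Y$ has totally disconnected fibers; this is the monotone-light factorization (\cite[Chapter XIII]{Nad}). Such a map does not lower dimension (\cite[Theorem VI.7]{HW}), so $\dim Y\leq n$. Therefore the Alexander--Spanier cohomology of $(Y,Y')$ vanishes in degrees above $n$ for every closed $Y'\subset Y$. The natural map from Alexander--Spanier to singular cohomology is an isomorphism for a manifold relative to its boundary (\cite[Chapter 6]{Sp}). It follows that a continuous map from $(Y,Y')$ to such a pair induces zero on singular cohomology, and hence on singular homology with field coefficients, in degrees above $n$.

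\subsection{Higher rank lattices}\label{lattices}
Let $K$ be a maximal compact subgroup of $G$, and let $X=G/K$ be the symmetric space, with base point $o$ and distance $d_X$. We parametrize a maximal split torus by a homomorphism $a:\mathbb R^r\to G$ with $d_X(o,a(u)o)=|u|$. Let ${\bf m}$ be the invariant probability measure on $\Gamma\backslash G$. Comparing volumes, one sees that the number of $\gamma\in\Gamma$ with $\gamma o$ in a given ball of radius $h$ is at most $ce^{ch}$, with $c$ independent of the ball.

\begin{thm}\label{cusp}
There is a constant $D>0$ with the following properties.
\begin{itemize}
\item[(1)] ${\bf m}\{\Gamma g: d_X(go,\Gamma o)>h\}\leq De^{-h/D}$ for all $h>0$.
\item[(2)] There is a continuous map $\rho:X\to X$ such that, for all $x\in X$,
\[ d_X(\rho(x),\Gamma o)\leq D,\qquad d_X(x,\rho(x))\leq D\,(1+d_X(x,\Gamma o)).\]
\end{itemize}
\end{thm}

Both statements are trivial for cocompact $\Gamma$. In general, (1) is in \cite[Section 5]{KM}, and the map in (2) is Leuzinger's projection onto the thick part (\cite{Le1,Le2}; see also \cite[Section 1.1]{LY}). The next theorem is the uniform decay of matrix coefficients (\cite{Co,Oh}).

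\begin{thm}\label{decay}
There are $c,\kappa>0$ such that, for every unitary representation $\Pi$ of $G$ without nonzero invariant vectors, every $K$-fixed vector $f$ and every $g\in G$,
\[ |\langle\Pi(g)f,f\rangle|\leq c\,e^{-\kappa d_X(o,go)}\|f\|^2.\]
\end{thm}

The group $\Gamma$ has property (T), so it is finitely generated and has finite abelianization. We use property (T) in the following form (\cite[Chapter 1]{BHV}): if a sequence $v_j$ in an orthogonal or unitary representation satisfies $\gamma v_j-v_j\to0$ for every $\gamma\in\Gamma$, then the distance from $v_j$ to the space of invariant vectors tends to $0$.

Finally, we need a consequence of Margulis superrigidity (\cite[Chapter IX]{Mar}) and the stability theorem of Thurston (\cite{Th}).

\begin{thm}\label{margulis}
Every homomorphism from a higher rank lattice of rank $r$ to $GL_d(\mathbb R)$ with $d\leq r$, or to a compact connected Lie group of rank less than $r$, has finite image.
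\end{thm}

\begin{thm}\label{thurston}
Let a finitely generated group with finite abelianization act by $C^1$ diffeomorphisms on a connected manifold. If it fixes a point and acts trivially on the tangent space there, then the action is trivial.
\end{thm}

\section{Local conditions for recurrence}

In this section $\Gamma$ may be any group acting by homeomorphisms on a connected $d$-manifold $M$ of finite type, and $r$ may be any positive integer. We put $k=k(M)$ and take homology with coefficients in $\mathbb F$. Fix a finite symmetric set $S\subset\Gamma$ containing the identity, and let $Q=[0,1]^r$.

An {\it $S$-window} is a rectilinear triangulation $\mathcal T$ of $Q$ together with a {\it label} $\gamma_v\in\Gamma$ for each vertex $v$, such that $\gamma_v^{-1}\gamma_w\in S$ whenever $v$ and $w$ are adjacent. Its {\it size} is the number of distinct labels. A {\it crossing} is a sequence of distinct labels $\gamma_0,\dots,\gamma_L$ such that $\gamma_i^{-1}\gamma_{i+1}\in S$ for all $i$, and $\gamma_0,\gamma_L$ are the labels of two vertices on opposite facets of $Q$.

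When $M=\mathbb R$, the position of $\gamma_v0$ orders the labels, and one finds crossings by following the places where $\gamma_v0$ passes a given point $y$. Along them $\gamma_v^{-1}y$ stays bounded. We now give a version of this observation in all dimensions.

For a window and a compact set $C\subset M$, let
\[ \mathcal B=\{(t,y)\in Q\times M:\ \gamma_v^{-1}y\in C\text{ for each vertex $v$ whose open star contains }t\}\]
and $\partial\mathcal B=\mathcal B\cap(\partial Q\times M)$. These sets are compact.

\begin{lem}\label{cycle}
There is a compact set $C\subset M$, depending only on $S$ and the action, such that for every $S$-window the map
\[ H_{r+k}(\mathcal B,\partial\mathcal B)\longrightarrow H_{r+k}(Q\times M,\partial Q\times M)\]
is nonzero.
\end{lem}

\begin{proof}
Since $M$ is of finite type, there is a compact set $C_0$ with $H_*(C_0)\to H_*(M)$ onto. Every translate $\gamma C_0$ has the same property. Given $C_j$, the set $SC_j$ lies in a compact submanifold with boundary, whose homology is finite dimensional. So we can choose a compact set $C_{j+1}\supset SC_j$ such that every cycle in $SC_j$ that bounds in $M$ bounds in $C_{j+1}$. Put $C=SC_r$.

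Given a window, consider the double complex
\[ E_{p,q}=\Delta_p(Q,\partial Q)\otimes {\rm Sing}_q(M),\]
formed from the relative simplicial chains of $\mathcal T$ and the singular chains of $M$, with anticommuting differentials $\partial'$ and $\partial''$. Its elements are sums $\sum\sigma\otimes c_\sigma$ over the simplices not contained in $\partial Q$. For each $\sigma$ let $\gamma_\sigma$ be the label of one of its vertices. Call such a sum {\it $j$-controlled} if each $c_\sigma$ is supported in $\gamma_\sigma C_j$.

Fix $0\neq z\in H_k(M)$. Orient the $r$-simplices coherently and put $Z_r=\sum\sigma\otimes c_\sigma$, where $c_\sigma$ is a cycle in $\gamma_\sigma C_0$ representing $z$. By descending induction we construct $(r-p)$-controlled elements $Z_p\in E_{p,r+k-p}$ with
\[ \partial'Z_{p+1}+\partial''Z_p=0\qquad(0\leq p<r).\]
Suppose that $Z_r,\dots,Z_p$ are given, with $p\geq1$. Then $W=\partial'Z_p$ satisfies $\partial'W=\partial''W=0$, so it defines a $\partial'$-cycle
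\[ [W]\in\Delta_{p-1}(Q,\partial Q)\otimes H_{r+k-p}(M).\]
If $p=r$, then $[W]=0$, because all the $c_\sigma$ represent the same class. If $p<r$, then $[W]$ is a $\partial'$-boundary, because $H_{p-1}(Q,\partial Q)=0$. In that case $[W]=[\partial'Z']$ for some $0$-controlled $Z'$ with $\partial''Z'=0$. Replacing $Z_p$ by $Z_p-Z'$ preserves the earlier equations and makes $[W]=0$. Now the coefficient of a simplex $\tau$ in $W$ is a cycle in $\gamma_\tau SC_{r-p}$ that bounds in $M$. It therefore bounds in $\gamma_\tau C_{r-p+1}$, and this gives $Z_{p-1}$.

The sum $Z=Z_r+\dots+Z_0$ is a cycle of the total complex. It is not a boundary, since the coefficient of an $r$-simplex in a boundary is null-homologous in $M$. The cross product induces an isomorphism from the homology of the total complex to $H_*(Q\times M,\partial Q\times M)$. It takes $Z$ to a relative cycle supported in $\bigcup_\sigma\sigma\times\gamma_\sigma C_r$, which is contained in $\mathcal B$.
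\end{proof}

\begin{prop}\label{crossing}
Let $C$ be as in Lemma \ref{cycle}, and suppose that $r+k>d+m$. Let $F_\gamma:M\to\mathbb R^m$, $\gamma\in\Gamma$, be continuous maps and let $b\geq 0$ be such that
\[ |F_{\gamma s}(y)-F_\gamma(y)|_\infty\leq b\quad\text{whenever }s\in S\text{ and }\gamma^{-1}y\in C.\]
Then for every $S$-window there are a crossing $\gamma_0,\dots,\gamma_L$ and a point $y\in M$ with
\[ \gamma_i^{-1}y\in C\quad\text{and}\quad|F_{\gamma_i}(y)-F_{\gamma_0}(y)|_\infty\leq2b\qquad(0\leq i\leq L).\]
\end{prop}

\begin{proof}
Let $\beta_v(t)$ be the barycentric coordinates of $t\in Q$, and define
\[ \Phi:\mathcal B\to M\times\mathbb R^m,\qquad \Phi(t,y)=\Big(y,\ \sum_v\beta_v(t)F_{\gamma_v}(y)\Big).\]

{\bf Claim.} Some connected component of a fiber of $\Phi$ meets both $\{t_i=0\}$ and $\{t_i=1\}$ for some $i$.

\medskip

{\it Proof of the Claim.} Suppose not, and let $h:\mathcal B\to Y$ be the quotient map onto the space of components of fibers. For each $i$ the images of $\mathcal B\cap\{t_i=0\}$ and $\mathcal B\cap\{t_i=1\}$ are disjoint closed sets. Choose a continuous function $\tau_i:Y\to[0,1]$ equal to $0$ on the first and to $1$ on the second. The coordinate $y$ also descends to $Y$, so we get a map of pairs
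\[ \Psi=(\tau_1,\dots,\tau_r,y):(Y,h(\partial\mathcal B))\to(Q\times M,\partial Q\times M).\]
Linear interpolation in $Q$ is a homotopy of maps of pairs from $\Psi\circ h$ to the inclusion of $(\mathcal B,\partial\mathcal B)$. By Section \ref{dimension}, $\Psi$ induces zero on $H_{r+k}$, since $r+k>d+m$. This contradicts Lemma \ref{cycle}.

\medskip

Let $B\times\{y\}$ be a component given by the Claim, and let $(y,\lambda)$ be its image under $\Phi$. Consider the vertices whose open stars meet $B$. These stars cover the connected set $B$, and two of them can meet only if their vertices are adjacent. So these vertices span a connected graph, which has vertices on two opposite facets. For each such vertex $v$ we have $\gamma_v^{-1}y\in C$. Moreover, $\lambda$ is a convex combination of points $F_{\gamma_vs}(y)$ with $s\in S$, so $|F_{\gamma_v}(y)-\lambda|_\infty\leq b$. Take the labels along a path in this graph between the two facets. Erasing the loops in this sequence gives the required crossing.
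\end{proof}

\section{Recurrence and invariant measures}

In this section we work under the hypotheses of Theorem \ref{main1}. We first turn crossings into lower bounds for matrix coefficients of $\pi$. We then apply these bounds to windows that come from random flats.

\begin{lem}\label{linear}
Let $b\geq1$, $N\geq1$ and $L\leq N$. Let $B_i:E\to E_i$, $0\leq i\leq L$, be linear isomorphisms between Euclidean spaces of dimension $d$. Suppose that $\|(B_{i+1}B_i^{-1})^{\pm1}\|\leq b$ for all $i$, and that the $p$-th singular values of $B_i$ and $B_0$ differ by a factor of at most $b$ for all $i$ and $p$. Then, for all $i$ and $j$,
\[ \|B_jB_i^{-1}\|\leq3b^2(db^3N)^{d-1}.\]
\end{lem}

\begin{proof}
Let $e^{\lambda_1}\geq\dots\geq e^{\lambda_d}$ be the singular values of $B_0$, and put $A={\rm diag}(e^{\lambda_p})$. The singular value decomposition gives $B_i=U_iAk_i$, where $k_i:E\to\mathbb R^d$ is an isometry and $\|U_i^{\pm1}\|\leq b$. If $|i-i'|=1$, the orthogonal matrix $O=k_{i'}k_i^{-1}$ satisfies $\|AO^{\pm1}A^{-1}\|\leq b^3$. Since $O^{-1}$ is the transpose of $O$, we get
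\[ |O_{pq}|\leq b^3e^{-|\lambda_p-\lambda_q|}.\]
Put $h=\log(db^3N)$. Choose numbers $\lambda_p'$ with $\lambda'_p-\lambda'_{p+1}=\max\{\lambda_p-\lambda_{p+1}-h,0\}$, and let $A'={\rm diag}(e^{\lambda'_p})$. For all $p$ and $q$, either $\lambda'_p=\lambda'_q$ or $|\lambda'_p-\lambda'_q|\leq|\lambda_p-\lambda_q|-h$. Hence each entry of $A'OA'^{-1}-O$ has absolute value at most $b^3e^{-h}=1/(dN)$, and $\|A'OA'^{-1}\|\leq1+1/N$. Multiplying at most $N$ such matrices gives $\|A'k_jk_i^{-1}A'^{-1}\|\leq3$. The lemma now follows from
\[ B_jB_i^{-1}=U_j(AA'^{-1})(A'k_jk_i^{-1}A'^{-1})(A'A^{-1})U_i^{-1}\]
and the inequality $\|AA'^{-1}\|\,\|A'A^{-1}\|\leq e^{(d-1)h}$.
\end{proof}

The next lemma is the only place where H\"older continuity is used.

\begin{lem}\label{nonlinear}
Let $S\subset\Gamma$ be finite, let $C\subset M$ be compact, and let $C'$ be the closed $1$-neighborhood of $C$. There is $c_0\geq1$ with the following property. Let $N,P\geq1$ and $L\leq N$. Let $x_0,\dots,x_L\in C$ satisfy $x_{i+1}=s_ix_i$ with $s_i\in S$, and suppose that
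\[ \|(D_{x_i}(s_{j-1}\cdots s_i))^{\pm1}\|\leq P\qquad(0\leq i<j\leq L).\]
Put $\gamma=s_{L-1}\cdots s_0$ and $\eta=(2c_0NP)^{-1/\alpha}$. Then every $x$ within distance $\eta/(2P)$ of $x_0$ satisfies $x,\gamma x\in C'$ and $\|(D_x\gamma)^{\pm1}\|\leq8P$.
\end{lem}

\begin{proof}
Put $f_i=\exp_{x_{i+1}}^{-1}\circ s_i\circ\exp_{x_i}$ and $A_i=D_0f_i$. By compactness we can choose $c_0$, depending only on $S$ and $C$, such that the following holds for $|v|\leq c_0^{-1/\alpha}$: the derivatives at $v$ of the exponential charts centered in $C$, and their inverses, have norm at most $2$; each $f_i$ is defined at $v$; and
\[ \|(D_vf_i)^{\pm1}-A_i^{\pm1}\|\leq c_0|v|^\alpha.\]
Let $|v_0|\leq\eta/(2P)$ and $v_{i+1}=f_i(v_i)$. If $|v_i|\leq\eta$ for all $i<j$, then
\[ v_j=A_{j-1}\cdots A_0v_0+\sum_{i<j}A_{j-1}\cdots A_{i+1}\big(f_i(v_i)-A_iv_i\big)\]
has norm at most $\eta/2+NPc_0\eta^{1+\alpha}=\eta$. So $|v_j|\leq\eta$ for all $j$, which proves the first assertion.

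Now write $D_{v_i}f_i=A_i+\Delta_i$ and expand the product of these maps. A term with $j$ factors $\Delta_i$ has norm at most $P^{j+1}(c_0\eta^\alpha)^j$. Thus the product has norm at most $P(1+Pc_0\eta^\alpha)^N\leq2P$. The same computation applies to its inverse. The two charts contribute a factor of at most $4$.
\end{proof}

\begin{prop}\label{coefficient}
For every finite symmetric set $S\subset\Gamma$ containing the identity, there are a nonnegative $\xi\in L^2(\widehat M)$ and $c_1>0$ such that every $S$-window of size $N$ has vertices $v,w$ on opposite facets with
\[ \langle\pi(\gamma_v)\xi,\pi(\gamma_w)\xi\rangle\geq(2N)^{-c_1}.\]
\end{prop}

\begin{proof}
Take $C$ from Lemma \ref{cycle} and $C'$ from Lemma \ref{nonlinear}. Put
\[ \xi(x,q)={\bf 1}_{C'}(x)\,e^{-\beta\delta(q,q_x)},\]
with $\beta$ so large that $\xi\in L^2(\widehat M)$.

Let $F_\gamma(y)\in\mathbb R^d$ be the vector of logarithms of the singular values of $D_y(\gamma^{-1})$, in decreasing order. Let $b_0\geq1$ be a bound for $\|(D_xs)^{\pm1}\|$ over $s\in S$ and $x\in C$. Since $r+k(M)>2d$, Proposition \ref{crossing} applies with $m=d$ and $b=\log b_0$. It gives a crossing $\gamma_0,\dots,\gamma_L$, with $L<N$, and a point $y$. The maps $B_i=D_y(\gamma_i^{-1})$ satisfy the hypotheses of Lemma \ref{linear} with $b=b_0^2$. Hence Lemma \ref{nonlinear} applies to $x_i=\gamma_i^{-1}y$ and $s_i=\gamma_{i+1}^{-1}\gamma_i$, with $P$ a constant multiple of $N^{d-1}$. For $\gamma=\gamma_L^{-1}\gamma_0$ we have
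\[ \langle\pi(\gamma_0)\xi,\pi(\gamma_L)\xi\rangle=\int_{\widehat M}\xi(x,q)\,\xi(\gamma(x,q))\,{\rm Jac}_x(\gamma)^{1/2}.\]
Consider the points $(x,q)$ with $x$ within distance $\eta/(2P)$ of $x_0$ and $\delta(q,q_x)\leq1$. They form a set of measure at least a constant multiple of $(\eta/P)^d$. On this set the integrand is at least
\[ e^{-\beta}\cdot e^{-\beta(1+\sqrt d\log8P)}\cdot(8P)^{-d/2}.\]
Both $P$ and $1/\eta$ are bounded by powers of $2N$ that do not depend on the window, so the proposition follows.
\end{proof}

\begin{prop}\label{measure}
The action preserves an absolutely continuous probability measure $\mu$ on $M$, and a measurable Riemannian metric defined $\mu$-almost everywhere.
\end{prop}

\begin{proof}
Take $D$ and $\rho$ from Theorem \ref{cusp}. Put $S=\{\gamma\in\Gamma:d_X(o,\gamma o)\leq2D+1\}$, and take $\xi$ from Proposition \ref{coefficient}. Let $\Pi$ be the representation of $G$ induced from $\pi$. It acts by right translation on the functions $f:G\to L^2(\widehat M)$ that satisfy $f(\gamma g)=\pi(\gamma)f(g)$ and are square integrable over $\Gamma\backslash G$. By the orbit count in Section \ref{lattices}, for large $\beta'$ the formula
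\[ f(g)=\sum_{\gamma\in\Gamma}e^{-\beta'd_X(\gamma o,go)}\pi(\gamma)\xi \]
defines a bounded function of this kind. It is fixed by $K$, and all its terms are nonnegative. For an integer $R$, put $I_R=\{0,\dots,R\}^r$. The constants $c_i$ below depend neither on $R$ nor on $g$.

\medskip

{\bf Claim.} For all large $R$,
\[ \sum_{u,u'\in I_R,\ |u-u'|\geq R}\langle\Pi(a(u))f,\Pi(a(u'))f\rangle\geq R^{-c_2}.\]

{\it Proof of the Claim.} By Theorem \ref{cusp}(1) and the invariance of ${\bf m}$, there is $c_3$ such that the set
\[ \Omega_R=\{\Gamma g: d_X(ga(u)o,\Gamma o)\leq c_3\log R\text{ for all }u\in I_R\}\]
has measure at least $1/2$ for large $R$. Fix $g$ with $\Gamma g\in\Omega_R$, and define $\omega:Q\to X$ by $\omega(t)=\rho(ga(Rt)o)$. Triangulate $Q$ so finely that the image of each simplex under $\omega$ has diameter at most $1$. For each vertex $v$ choose $\gamma_v\in\Gamma$ with $d_X(\gamma_vo,\omega(v))\leq D$. This is an $S$-window.

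Let $u(v)\in I_R$ be obtained by rounding down the coordinates of $Rv$. Theorem \ref{cusp}(2) gives
\[ d_X(\gamma_vo,\,ga(u(v))o)\leq c_4\log R.\]
By the orbit count, the size of the window is at most $R^{c_5}$, however fine the triangulation is. Let $v,w$ be the vertices given by Proposition \ref{coefficient}. They lie on opposite facets, so $|u(v)-u(w)|\geq R$. Keeping one term from each series, we find
\[ \langle f(ga(u(v))),f(ga(u(w)))\rangle\geq R^{-2\beta'c_4}(2R^{c_5})^{-c_1}.\]
All the quantities $\langle f(ga(u)),f(ga(u'))\rangle$ are nonnegative, for every $g\in G$. Summing over $u,u'$ and integrating over $\Gamma\backslash G$ proves the Claim.

\medskip

If $\Pi$ had no nonzero invariant vector, Theorem \ref{decay} would bound the sum in the Claim by $c(R+1)^{2r}e^{-\kappa R}\|f\|^2$, which is impossible for large $R$. So $\Pi$ has a nonzero invariant vector. This is an almost everywhere constant function on $G$, and after normalization its value is a $\pi$-invariant unit vector $\psi$.

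The function $|\psi|^2$ is the density of an invariant probability measure on $\widehat M$. Its projection $\mu$ to $M$ is invariant and absolutely continuous, and its conditional measures $\nu_x$ on the fibers are equivariant. Let $j(x)$ be the least positive integer such that some ball of that radius has $\nu_x$-measure greater than $1/2$. Any two such balls meet, so their centers form a bounded set. The circumcenter of this set is an inner product on $T_xM$ that depends measurably and equivariantly on $x$.
\end{proof}

\section{Finiteness for actions with an invariant measure}

In this section $\Gamma$ is a higher rank lattice of rank $r>d$ acting by $C^1$ diffeomorphisms on a $d$-manifold $M$. We assume that it preserves an absolutely continuous probability measure $\mu$ and a measurable Riemannian metric, the latter being defined on an invariant set $M_0$ of full $\mu$-measure. For closed $M$ and high regularity, Lee and Miller show that such an action preserves a continuous metric (\cite[Theorem 1.4]{LM}). Since neither assumption is available to us, we look directly for a finite orbit.

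For volume preserving actions on compact manifolds, the first lemma is due to Zimmer (\cite{Zi}). We adapt his argument.

\begin{lem}\label{spectrum}
There are a compact metrizable group $H$, a homomorphism $\Gamma\to H$ with dense image, and a measurable map $\varphi:H\to M_0$ such that $\varphi(\gamma h)=\gamma\varphi(h)$ for all $\gamma\in\Gamma$ and Haar-almost all $h\in H$.
\end{lem}

\begin{proof}
For $x\in M_0$, let $B(x,t)$ be the image under $\exp_x$ of the ball of radius $t$ for the invariant inner product on $T_xM$. By the Lebesgue differentiation theorem, $t^{-d}\mu(B(x,t))$ has a positive finite limit as $t\to0$, for $\mu$-almost every $x$. Given $x$, $\gamma$ and $\varepsilon>0$, the invariance of the metric gives
\[ B(x,(1-\varepsilon)t)\subset\gamma^{-1}B(\gamma x,t)\subset B(x,(1+\varepsilon)t)\]
for small $t$. By dominated convergence, the unit vectors
\[ f_t(x,y)=\mu(B(x,t))^{-1/2}\,{\bf 1}_{B(x,t)}(y)\]
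of $L^2(\mu\times\mu)$ satisfy $\gamma f_t-f_t\to0$ for each $\gamma$. Property (T) gives invariant vectors at distance $o(1)$ from $f_t$. Squaring and truncating them, we obtain bounded invariant functions $p_t\geq0$ with $\|p_t-f_t^2\|_1\to0$. The invariant set of those $x$ with $\int p_t(x,y)\,d\mu(y)>2$ has measure $o(1)$. We redefine $p_t(x,\cdot)$ to be $0$ for such $x$, which does not affect the convergence.

The integral operator $T_t$ with kernel $p_t$ is compact and commutes with $\Gamma$. So its range lies in the closed span of the finite dimensional invariant subspaces of $L^2(\mu)$. For $\psi\in C_c(M)$ we have $|T_t\psi|\leq2\|\psi\|_\infty$ and $T_t\psi\to\psi$ in measure. Hence that closed span is all of $L^2(\mu)$.

It follows that the closure $H$ of the image of $\Gamma$ in the group of automorphisms of $(M,\mu)$, with the topology of convergence in measure, is compact. Choose a jointly measurable version of $(h,x)\mapsto hx$. For each $\gamma$ and $h$ we have $hx\in M_0$ and $(\gamma h)x=\gamma(hx)$ for almost all $x$. By Fubini's theorem, we can take $\varphi(h)=hx$ for a suitable $x$, after a change on a null set.
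\end{proof}

The next proof uses a measurable version of the classical doubling argument that rules out small subgroups in differentiable actions (see \cite[Chapter V]{MZ}).

\begin{prop}\label{finite orbit}
A finite index subgroup of $\Gamma$ fixes a point of $M$.
\end{prop}

\begin{proof}
Take $H$ and $\varphi$ from Lemma \ref{spectrum}. Since $\Gamma$ has dense image, it acts ergodically on $H$ by left translations. Embed $M$ smoothly in a Euclidean space $E$. For $h\in H$, let $\|\cdot\|_h$ be the Euclidean norm on $E$ that is the orthogonal sum of the invariant metric on $T_{\varphi(h)}M$ and the standard metric on the normal space. We write $w^\top$ for the tangential part of a vector $w$.

Let $\mathcal H$ be the real Hilbert space of measurable fields $v(h)\in T_{\varphi(h)}M$ with $\int\|v(h)\|_h^2\,dh<\infty$. The formula $(\gamma v)(\gamma h)=D_{\varphi(h)}\gamma\,v(h)$ defines an orthogonal representation on $\mathcal H$. Let $V$ be its space of invariant vectors. By ergodicity, the pointwise inner product of two elements of $V$ is constant. Thus $\dim V\leq d$, and a unit vector of $V$ has pointwise norm $1$ almost everywhere.

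For $n\in H$ put
\[ w_n(h)=\varphi(hn)-\varphi(h)\in E.\]
The map $n\mapsto w_n$ is continuous for convergence in measure, and $J=\{n:w_n=0\text{ a.e.}\}$ is a closed subgroup. If $n\notin J$, then $w_n\neq0$ almost everywhere, by ergodicity. Let $\ell(n)$ be the smallest median of the function $\|w_n(h)\|_h$. Then $\ell(n)>0$ exactly when $n\notin J$, and $\ell(n)\to0$ as $n\to e$. For $n\notin J$ define
\[ e_n(h)=w_n(h)^\top/\|w_n(h)\|_h,\]
and let $\theta(n)$ be the orthogonal projection of $e_n\in\mathcal H$ to $V$. By bounded convergence, $\theta$ is continuous on $H\setminus J$.

\medskip

{\bf Claim 1.} If $n_j\to e$ and $n_j\notin J$, then along a subsequence $w_{n_j}/\ell(n_j)$ converges in measure to a unit vector $v\in V$.

\medskip

{\it Proof of Claim 1.} Write $w_j=w_{n_j}$ and $e_j=e_{n_j}$. We may assume that $w_j\to0$ almost everywhere. For almost every $h$ and every $\gamma$, differentiability at $\varphi(h)$ gives
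\[ w_j(h)=w_j(h)^\top+o(|w_j(h)|),\qquad w_j(\gamma h)=D_{\varphi(h)}\gamma\,w_j(h)^\top+o(|w_j(h)|).\]
Hence $\|w_j(\gamma h)\|_{\gamma h}/\|w_j(h)\|_h\to1$ almost everywhere. Moreover, $\|e_j\|\to1$ and $\gamma e_j-e_j\to0$ in $\mathcal H$. By property (T) and the finite dimensionality of $V$, a subsequence of $e_j$ converges to a unit vector $v\in V$. Along it, $w_j(h)/\|w_j(h)\|_h\to v(h)$ in measure.

Let $\chi_j(h)$ be $\log(\|w_j(h)\|_h/\ell(n_j))$, truncated to take values in $[-1,1]$. Then $\chi_j\circ\gamma-\chi_j\to0$ in $L^2(H)$ for each $\gamma$. By property (T) and ergodicity, the distance from $\chi_j$ to the constants tends to $0$. Since $0$ is a median of $\chi_j$, we conclude that $\chi_j\to0$ in measure. This proves Claim 1.

\medskip

{\bf Claim 2.} There is a neighborhood $U$ of $e$ such that, for all $n\in U\setminus J$,
\[ \ell(n)\leq1,\qquad\ell(n^2)\geq\tfrac32\ell(n),\qquad\theta(n)\neq\theta(n^{-1}).\]

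{\it Proof of Claim 2.} Otherwise there are counterexamples $n_j\to e$, and we may assume that $w_{n_j}/\ell(n_j)\to v$ as in Claim 1. Right translations preserve Haar measure, and $v(hn_j^{\pm1})\to v(h)$ in measure. So the identities
\[ w_{n^2}(h)=w_n(h)+w_n(hn),\qquad w_{n^{-1}}(h)=-w_n(hn^{-1})\]
show that $w_{n_j^2}/\ell(n_j)\to2v$ and $w_{n_j^{-1}}/\ell(n_j)\to-v$ in measure. Therefore $\ell(n_j^2)/\ell(n_j)\to2$, $\theta(n_j)\to v$ and $\theta(n_j^{-1})\to-v$. Since also $\ell(n_j)\to0$, this is a contradiction.

\medskip

By the Peter--Weyl theorem, $U$ contains a closed normal subgroup $H'$ such that $H/H'$ is a Lie group. If there were an element $n\in H'\setminus J$, Claim 2 would give $(3/2)^i\ell(n)\leq\ell(n^{2^i})\leq1$ for all $i$. So $H'\subset J$, and $\varphi$ factors almost everywhere through $H/H'$. Replacing $H$ by this quotient, we may assume from the start that $H$ is a Lie group.

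Let $\mathfrak m$ be a linear complement to the Lie algebra of $J$ in that of $H$. On a small sphere about the origin of $\mathfrak m$, the map
\[ Y\longmapsto\theta(\exp Y)-\theta(\exp(-Y))\in V\]
is defined, continuous and odd. By Claim 2 it never vanishes. The Borsuk--Ulam theorem gives $\dim\mathfrak m\leq\dim V\leq d$.

Let $H^0$ be the identity component of $H$, and let $\Gamma_0$ be its preimage in $\Gamma$. Then $\Gamma_0$ has finite index in $\Gamma$ and dense image in $H^0$. The connected manifold $H^0/(H^0\cap J)$ has dimension at most $d$. Let $H_1$ be the quotient of $H^0$ that acts faithfully on it. A torus acting faithfully on a connected manifold has a free orbit, so $H_1$ has rank at most $d<r$. By Theorem \ref{margulis}, the dense image of $\Gamma_0$ in the connected group $H_1$ is finite. Thus $H_1$ is trivial, that is, $H^0\subset J$. It follows that $\varphi$ is almost everywhere constant on $H^0$, and its value is fixed by $\Gamma_0$.
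\end{proof}

We can now deduce the theorems of the introduction.

\begin{proof}[Proof of Theorem \ref{main1}]
Since $k(M)\leq d$, we have $r>d$. By Propositions \ref{measure} and \ref{finite orbit}, a finite index subgroup $\Gamma_0$ fixes a point $x$. By Theorem \ref{margulis}, the kernel $\Gamma_1$ of its representation on $T_xM$ has finite index. Being a higher rank lattice, $\Gamma_1$ is finitely generated and has finite abelianization. So it acts trivially on $M$ by Theorem \ref{thurston}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The real rank of $SL_n(\mathbb R)$ is $n-1>2d$, and a contractible manifold is of finite type with $k(M)=0$. So Theorem \ref{main1} applies.
\end{proof}

\section{Examples and questions}\label{examples}

We begin with the hypotheses of Theorem \ref{main1}.

\begin{exa}
A finitely generated group $\Gamma$ is a quotient of the fundamental group of a closed surface. It acts freely and analytically on the corresponding covering surface. So the finite type condition cannot be dropped, whatever the rank. The linear action of $SL_n(\mathbb Z)$ on $\mathbb R^n$ shows that the lower bound on the rank has to grow at least linearly with $d$.
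\end{exa}

The next two examples are applications.

\begin{exa}
Let a lattice of rank at least $5$ act on $S^2$ by homeomorphisms, preserving a dendrite $T$, which may be a point. Suppose that the action is $C^{1+\alpha}$ off $T$, with no condition near $T$. The complement of $T$ is a dense open disk, so the action is finite by Theorem \ref{main1}. Thus for $n\geq6$ the infinite actions of $SL_n(\mathbb Z)$ on dendrites constructed in \cite[Section 6]{SX} have no extension to the sphere that is smooth off the dendrite.
\end{exa}

\begin{exa}
There is a finitely presented torsion-free group that contains every finitely presented torsion-free group (see \cite{Ch}). In particular, it contains the congruence subgroup of level $3$ in $SL_n(\mathbb Z)$ for every $n$. By Theorem \ref{main1}, it has no faithful $C^{1+\alpha}$ action on any connected manifold of finite type, and so on no Euclidean space.
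\end{exa}

The last example shows that the factor $2$ in our bound cannot be removed by sharpening Proposition \ref{crossing}.

\begin{exa}
Let $\mathbb Z^2$ act on $\mathbb R$ through $f(x)=x+1$ and the time-one map $g$ of the vector field $\sin(2\pi x)\partial_x$. Take $F_\gamma=\log(\gamma^{-1})'$, so that $r+k=d+m=2$. Since $g$ fixes the integers, the condition that $f^pg^qy$ lies in a given compact set confines $p$ to an interval of bounded length. As a function of $q$, the number $\log(g^q)'(y)$ is within a uniformly bounded distance of a piecewise linear function with slopes $\pm2\pi$ and at most one break. Hence the chains that satisfy the two conditions in the conclusion of Proposition \ref{crossing} have uniformly bounded diameter. For large $R$, none of them crosses the window labeled by $\{0,\dots,R\}^2$.
\end{exa}

A proof of the optimal bound would therefore have to use more of $G$ than its flats and the decay of its matrix coefficients.

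\begin{ques}
Let $\Gamma$ be a lattice in $SL_n(\mathbb R)$, where $2\leq d<n\leq2d+1$. Is every $C^\infty$ action of $\Gamma$ on $\mathbb R^d$ finite?
\end{ques}

\begin{ques}
Does Theorem \ref{main1} hold for $C^1$ actions?
\end{ques}

\end{document}
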